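\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\as}[1]{\langle #1\rangle}

\begin{document}

\title[N\'eel order without reflection positivity]{N\'eel order at large spin without reflection positivity}
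\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantum Heisenberg antiferromagnet of large spin has a spontaneous staggered magnetization, without assuming periodicity or reflection symmetry. The result holds in the ground state on bipartite graphs containing a rough copy of $\Z^2$. If there is a rough copy of $\Z^3$, it holds up to temperatures of the order of the squared spin. The couplings may vary arbitrarily between two positive bounds. In the ground state, the magnetization at a site differs from its classical value by a constant independent of the spin.

This covers Euclidean lattices with arbitrary bounded bond disorder, rhombic Penrose tilings and ferrimagnets. The proof combines the loop representation with the enumeration of Eulerian circuits and a deterministic energy inequality for subsets of $\Z^3$.
\end{abstract}

\maketitle

\section*{Introduction}

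In a classical antiferromagnet on a bipartite graph, the energy is minimized when the spins on the two sublattices point in opposite directions. For quantum spins this configuration is not even an eigenstate. Nevertheless, spin wave theory \cite{And} predicts that its order survives if the spin $S$ is large. This should happen in the ground state from dimension two on, and at positive temperature from dimension three on. Zero point fluctuations should reduce the magnetization from $S$ by a bounded amount only.

\smallskip

The rigorous theory rests on reflection positivity. Dyson, Lieb and Simon \cite{DLS} treated positive temperatures in dimension at least three. Ground states were treated in \cite{NP,KLS} for Euclidean lattices and in \cite{AKLT} for the hexagonal lattice; see \cite{CWNSK} for recent progress on the square lattice. The long range order obtained in this way implies a spontaneous staggered magnetization \cite{KT}.

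Reflection positivity requires exact mirror symmetries of the graph and of the couplings. It is lost when a single coupling is changed. The physical prediction makes no use of such symmetries, and it is an old problem to prove N\'eel order in their absence. The closest result known to us is in the recent preprint \cite{Hub}. There, order in the ground state is obtained for all couplings within a small relative distance of uniform ones, by comparison with reflection positive systems on bounded boxes. Large relative fluctuations of the couplings are not covered.

For other models more is known. Classical spins have been treated by renormalization \cite{Bal} and, in the presence of a special disorder, by a Bayesian argument \cite{GS}. Spontaneous magnetization of the quantum ferromagnet on $\Z^d$, $d\geq3$, was recently established in \cite{OAI}.

\smallskip

In this paper we solve the problem for antiferromagnets of large spin, with order understood as spontaneous staggered magnetization. The only geometric assumption is that the graph contains a rough copy of $\Z^2$ or $\Z^3$, which we call a \emph{grid}. Our main result (Theorem~\ref{main}) bounds the staggered magnetization at a site of the grid from below by
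$$S-C\qquad\text{and}\qquad S-C-\frac{C}{\beta S},$$
respectively in the ground state for a two-dimensional grid, and at inverse temperature $\beta$ for a three-dimensional grid. The ratio of the couplings can be as large as one likes, as it only enters the constant $C$. In particular, N\'eel order holds at large spin on every bipartite graph of bounded degree which is quasi-isometric to $\Z^d$, $d\geq2$ (Corollary~\ref{cor}).

We use the loop representation of \cite{Tot,AN,Nac}, in which the loss of magnetization is measured by the loops that do not reach the boundary. The loops that do reach it form a random electrical network. A sparse set of vertices is unlikely to carry a large loss \emph{and} to be well connected to the boundary within this network (Theorem~\ref{criterion}). This follows from the classical formula for the number of Eulerian circuits.

That estimate looks circular, since the network is damaged precisely where the loss is large. The circle is broken by a deterministic statement (Theorem~\ref{dichotomy}): whatever part of $\Z^3$ is damaged, either the origin is well connected to the boundary, or some sparse set of damaged sites, from a short list of candidates, is. The two statements are combined in Sections~\ref{sec-loops} and~\ref{sec-proof}.

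The sparse sets are the embedded binary trees of Sznitman \cite{Szn}, see also \cite{Rat}. The comparison of a non-reversible Green function with a symmetric energy is standard, see e.g. \cite{GL}. We use no statement from \cite{OAI} or \cite{Hub}, and we claim no priority for the general idea of comparing pinned loops with a Markov chain. Two known facts about the loop representation are proved in the appendices in the form in which we need them.

\section{Framework: magnets, states and grids}

In this section we define the model and state our geometric assumption.

\bigskip

Let $X$ be a countable set. A \emph{magnet} over $X$ consists of signs $\eps_x\in\{\pm1\}$, spins $s_x\in\{\frac12,1,\frac32,\ldots\}$ and a symmetric function $J:X\times X\to[0,\infty)$ with
$$J(x,x)=0\qquad\text{and}\qquad\sum_{y\in X}J(x,y)s_y<\infty,\qquad x\in X.$$
Let $\bS_x=(S^1_x,S^2_x,S^3_x)$ be the spin operators on $\C^{2s_x+1}$. For finite $\Lambda\subseteq X$, the Hamiltonians with \emph{free} and with \emph{N\'eel boundary conditions} act on $\bigotimes_{x\in\Lambda}\C^{2s_x+1}$ by
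$$H^0_\Lambda=-\sum_{\{x,y\}\subseteq\Lambda}J(x,y)\,\eps_x\eps_y\,\bS_x\cdot\bS_y,\qquad
H_\Lambda=H^0_\Lambda-\sum_{x\in\Lambda}h_x\eps_xS^3_x,$$
where $h_x=\sum_{y\notin\Lambda}J(x,y)s_y$. So, sites of opposite sign are coupled antiferromagnetically, and sites of equal sign ferromagnetically or not at all. The boundary term arises by freezing each spin outside $\Lambda$ at $(0,0,\eps_ys_y)$. The usual antiferromagnet is the case where $J$ is supported on the edges of a bipartite graph and $\eps$ labels the sublattices.

The Gibbs state and the ground state are
$$\as{\,\cdot\,}_{\Lambda,\beta}=\frac{\tr(\,\cdot\;e^{-\beta H_\Lambda})}{\tr e^{-\beta H_\Lambda}},\qquad
\as{\,\cdot\,}_{\Lambda,\infty}=\lim_{\beta\to\infty}\as{\,\cdot\,}_{\Lambda,\beta}.$$

\begin{definition}[Grids]
Let $K\geq2$ be an integer and $S>0$. A \emph{$d$-dimensional $(K,S)$-grid at $o\in X$} consists of a map $\varphi:\Z^d\to X$ with $\varphi(0)=o$ and, for each edge $\{i,j\}$ of $\Z^d$, a path $p_{ij}$ from $\varphi(i)$ to $\varphi(j)$, i.e., a sequence of one or more distinct sites, such that the following holds.
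\begin{itemize}
\item[(G1)] Each path has at most $K$ sites, and each site lies on at most $K$ paths.
\item[(G2)] Consecutive sites $x,y$ of a path satisfy $\eps_x\neq\eps_y$ and $J(x,y)\geq1$.
\item[(G3)] Each site $x$ on a path satisfies $S\leq s_x\leq KS$ and $\sum_yJ(x,y)s_y\leq KS$.
\end{itemize}
\end{definition}

The lower bound in (G2) merely fixes the unit of energy. Nothing is assumed about couplings between sites off the grid.

\section{N\'eel order}

In this section we state the main theorem and apply it to lattices. Its proof is completed in Section~\ref{sec-proof}.

\bigskip

\begin{theorem}[The main estimate]\label{main}
For every $K$ there exists $C\geq0$ such that the following holds for every magnet, every $S>0$, every finite $\Lambda\subseteq X$ and every $o\in\Lambda$.
\begin{itemize}
\item[(a)] If there is a two-dimensional $(K,S)$-grid at $o$, then
$$\eps_o\as{S^3_o}_{\Lambda,\infty}\geq s_o-C.$$
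\item[(b)] If there is a three-dimensional $(K,S)$-grid at $o$, then, for $0<\beta\leq\infty$,
$$\eps_o\as{S^3_o}_{\Lambda,\beta}\geq s_o-C-\frac{C}{\beta S}.$$
\end{itemize}
\end{theorem}

The boundary condition can be traded for an arbitrarily weak staggered field. For a subset $\Lambda$ of a graph, let $\partial\Lambda$ be the set of edges leaving it. Put $O_\Lambda=\sum_{x\in\Lambda}\eps_xS^3_x$, and let $m_\Lambda(\beta,h)$ be the expectation of $O_\Lambda/|\Lambda|$ in the Gibbs state of $H^0_\Lambda-hO_\Lambda$.

\begin{corollary}[Spontaneous staggered magnetization]\label{cor}
Let $X$ be a connected bipartite graph of bounded degree which is quasi-isometric to $\Z^d$, $d\geq2$, and let $a\geq1$. There exists $C\geq0$, depending only on the graph and on $a$, with the following property. Consider the antiferromagnet of spin $S$ with arbitrary couplings in $[1,a]$ on the edges. Let $\beta=\infty$ if $d=2$, and $0<\beta\leq\infty$ if $d\geq3$. Then, for every $h>0$ and all finite sets $\Lambda_n$ with $|\partial\Lambda_n|/|\Lambda_n|\to0$,
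$$\liminf_{n\to\infty}m_{\Lambda_n}(\beta,h)\geq S-C-\frac{C}{\beta S}.$$
\end{corollary}

\begin{proof}
Fix a quasi-isometry $\Z^d\to X$ and let $o\in X$. After a translation of $\Z^d$, the image of $0$ is at bounded distance from $o$, and we redefine it to be $o$. Restrict the map to a coordinate subspace of dimension $\min\{d,3\}$ and join the images of neighbors by geodesics. This gives a $(K,S)$-grid at $o$, with $K$ depending only on the graph and on $a$. Hence, Theorem~\ref{main} applies at every site.

For Hermitian matrices $H,H'$, the function $t\mapsto\log\tr e^{-\beta(H+t(H'-H))}$ is convex. Thus, the expectation of $H'-H$ in the Gibbs state of $H'$ is at most its expectation in that of $H$. Take $H=H_\Lambda$ and $H'=H^0_\Lambda-hO_\Lambda$. As $\|H_\Lambda-H_\Lambda^0\|\leq aS^2|\partial\Lambda|$, we obtain
$$m_\Lambda(\beta,h)\geq\frac{\as{O_\Lambda}_{\Lambda,\beta}}{|\Lambda|}-\frac{2aS^2|\partial\Lambda|}{h|\Lambda|}.$$
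This passes to $\beta=\infty$, and the claim follows.
\end{proof}

\begin{example}
The corollary applies to $\Z^d$ and to the hexagonal and diamond lattices, for every realization of couplings in $[1,a]$. It also applies to the edge graphs of the rhombic Penrose and Ammann--Beenker tilings. The theorem allows, in addition, unfrustrated interactions of infinite range, and different spins on the two sublattices.
\end{example}

\begin{remark}
\begin{itemize}
\item The two corrections in Theorem~\ref{main} have the orders predicted by spin wave theory. For large $S$, part (b) gives order for all temperatures below a constant multiple of $S^2$.
\item Some condition linking $S$ and $a$ is needed. At a fixed small spin, strongly dimerized couplings produce a disordered valence bond ground state, as is pointed out in \cite{Hub}. Our constants are very large, and we obtain nothing for small spins.
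\item We do not estimate the two-point function of the rotation invariant states of $H^0_\Lambda$, which is the quantity controlled by infrared bounds.
\end{itemize}
\end{remark}

\section{Routings and an energy criterion}\label{sec-routings}

In this section we study random decompositions of a directed graph into paths and cycles. We bound the density of the cycles in terms of the energy form of the paths.

\bigskip

A \emph{network} $\cN$ is a finite directed multigraph with vertex set $V\cup\{\rho\}$ in which each vertex $v$ has equal in- and out-degree $d(v)$. The vertex $\rho\notin V$ is the \emph{root}. An edge $e$ goes from $e^-$ to $e^+$, and \emph{self-edges} with $e^-=e^+$ are allowed. Functions on $V$ are real-valued and are always extended by $f(\rho)=0$.

A \emph{routing} $\pi$ consists of a bijection from the incoming to the outgoing edges at each $v\in V$. It decomposes the edge set into \emph{paths} from $\rho$ to $\rho$ and \emph{cycles} which avoid $\rho$. Both may visit a vertex of $V$ repeatedly. The edges on the paths are called \emph{rooted}. Let $c(\pi)$ be the number of cycles, and call $\pi$ \emph{acyclic} if $c(\pi)=0$. We give $\pi$ a probability proportional to $2^{c(\pi)}$. Let $\ell(v)$ be the total number of passages of cycles through $v$, and put
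$$q(v)=\frac{\ell(v)+2}{d(v)+2}\in(0,1].$$

\begin{lemma}[Self-edges]\label{self}
Let $\cN^+$ arise from $\cN$ by adding a self-edge $e$ at $v\in V$. Deleting $e$ from its path or cycle turns the random routing of $\cN^+$ into the random routing of $\cN$. Given the latter, $e$ lies on a cycle with probability $q(v)$. For each $u\in V$, the expectation of $q(u)$ is the same in both networks.
\end{lemma}

\begin{proof}
A routing of $\cN$ has $d(v)+1$ preimages. In $d(v)$ of them, $e$ is inserted into a passage through $v$ and the weight is unchanged. In the last one, $e$ forms a cycle by itself and the weight is doubled. This gives the first two claims. The conditional expectation of the new value of $q(v)$ is $(\ell(v)+2+q(v))/(d(v)+3)=q(v)$. At other vertices $q$ does not change.
\end{proof}

For a set $F$ of edges, define the energy
$$Q_F(f)=\frac12\sum_{e\in F}(f(e^+)-f(e^-))^2.$$
The \emph{Laplacian} of a network acts on functions on the vertices of $V$ of positive degree by
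$$Lf(v)=\sum_{e:\,e^-=v}(f(v)-f(e^+)).$$
It need not be symmetric. However, as in- and out-degrees agree, the full edge set $E$ satisfies
\begin{equation}\label{green}
\sum_vf(v)Lf(v)=Q_E(f).
\end{equation}
If an acyclic routing exists, then each vertex of positive degree has a directed path to $\rho$. In this case $G=L^{-1}$ exists and has non-negative entries, by the Neumann series for the random walk killed at $\rho$.

The BEST theorem and the matrix tree theorem \cite[Section~5.6]{Sta} state that a connected network has $\det L\cdot\prod_{v\in V\cup\{\rho\}}(d(v)-1)!$ Eulerian circuits. Each acyclic routing corresponds to $(d(\rho)-1)!$ of them, one for each cyclic order of its paths. Hence, the number of acyclic routings is
\begin{equation}\label{best}
\det L\cdot\prod_{v\in V,\ d(v)>0}(d(v)-1)!.
\end{equation}
This remains true if some vertex of positive degree is not connected to $\rho$, since both numbers are then zero.

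\begin{lemma}[Where a path ends]\label{exit}
Suppose that $\cN$ has an acyclic routing. Let $a$ be an edge from $\rho$ to $v\in V$ and $b$ an edge from $u\in V$ to $\rho$. In a uniformly chosen acyclic routing, the path starting with $a$ ends with $b$ with probability $G(v,u)$.
\end{lemma}

\begin{proof}
Replace $b$ and $a$ by one edge from $u$ to $v$. This changes neither the degrees on $V$ nor the set of routings. A routing is acyclic in the new network if and only if it is acyclic in $\cN$ and its path starting with $a$ does not end with $b$. The new Laplacian $L'$ is obtained by subtracting $1$ from the entry $L(u,v)$. Thus, $\det L'=(1-G(v,u))\det L$, and \eqref{best} gives the claim.
\end{proof}

For $A\subseteq V$ and $\lambda>0$, consider the following property of an edge set $F$:
\begin{equation}\label{trace}
\lambda\sum_{v\in A}f(v)^2\leq Q_F(f)\qquad\text{for all }f:V\to\R.
\end{equation}
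It persists when $F$ is enlarged. Let $\cT(A,\lambda)$ be the event that it holds for the set of rooted edges.

\begin{theorem}[The energy criterion]\label{criterion}
For every network, every $A\subseteq V$ and every $\lambda>0$,
$$\EE\Big[1_{\cT(A,\lambda)}\prod_{v\in A}q(v)\Big]\leq\Big(\frac4\lambda\Big)^{|A|}.$$
\end{theorem}

\begin{proof}
\emph{Step 1.} Consider any network on $V\cup\{\rho\}$ which has an acyclic routing. Distinguish $k$ edges from $\rho$ to distinct vertices of $A$, and $k$ edges from distinct vertices of $A$ to $\rho$. Call an acyclic routing \emph{special} if each path starting with a distinguished edge also ends with one, and the edges of the other paths satisfy \eqref{trace}. We claim that the proportion of special routings among the acyclic ones is at most $(2/\lambda)^k$.

We use induction on $k$, the case $k=0$ being trivial. We may assume that a special routing exists. Then the full edge set satisfies \eqref{trace}. Let $A^+$ be the set of heads of the distinguished edges leaving $\rho$, and $A^-$ the set of tails of those entering $\rho$. Put $W=A^+\cup A^-$ and $f=G1_W$. By \eqref{green} and \eqref{trace},
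$$\sum_{v\in W}f(v)=Q_E(f)\geq\lambda\sum_{v\in W}f(v)^2\geq\frac{\lambda}{2k}\Big(\sum_{v\in W}f(v)\Big)^2.$$
So the left-hand side is at most $2k/\lambda$. As $G\geq0$, there is $v\in A^+$ with
$$\sum_{u\in A^-}G(v,u)\leq f(v)\leq\frac2\lambda.$$
By Lemma~\ref{exit}, the path starting with the distinguished edge to $v$ ends with a distinguished edge with probability at most $2/\lambda$. Condition on such a path and delete it. What remains is a uniform acyclic routing of a network with $k-1$ distinguished edges of each kind. It is special if the original routing is. This proves the claim.

\smallskip

\emph{Step 2.} Add a self-edge $e_v$ at each $v\in A$. Inserting it into a cycle, or as a cycle of its own, changes neither the rooted edges nor $q$ at other vertices. By Lemma~\ref{self}, the expectation in the theorem is therefore the probability, in the enlarged network, that all $e_v$ lie on cycles and $\cT(A,\lambda)$ holds.

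Condition on the collection of those cycles which contain no $e_v$, and delete them. Then cut each $e_v$ into an edge from $v$ to $\rho$ and an edge from $\rho$ to $v$, and distinguish these edges. The routings compatible with the conditioning correspond bijectively to the acyclic routings of the resulting network. Up to a common factor their weights lie between $1$ and $2^{|A|}$, since at most $|A|$ cycles contain some $e_v$. Our event implies that the routing is special. By Step~1, its conditional probability is at most $2^{|A|}(2/\lambda)^{|A|}$.
\end{proof}

\section{A dichotomy for subsets of $\Z^3$}

In this section we find sets to which the energy criterion can be applied. The argument is deterministic, and it is the only place where the dimension matters.

\bigskip

Boxes are subsets of $\Z^3$ and distances are taken in the maximum norm. Neighbors and connectedness refer to the usual edges of $\Z^3$. Put
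$$r=10^5,\qquad D(z)=rz+[-2r,2r]^3.$$
Let $\cA_0(z)=\{\{z\}\}$. Let $\cA_{k+1}(z)$ consist of all unions $A_1\cup A_2$ with $A_i\in\cA_k(z_i)$, where $z_1,z_2\in rz+[-3r,3r]^3$ are at distance greater than $8$. Every set in $\cA_k(z)$ lies within distance $3(r+\dots+r^k)\leq4r^k$ of $r^kz$. Thus, these unions are disjoint, and the sets in $\cA_k(z)$ have $2^k$ elements. We put $\cA_k=\bigcup_{z\in D(0)}\cA_k(z)$. Counting the choices at the nodes of a binary tree gives
\begin{equation}\label{count}
|\cA_k|\leq(6r+1)^{6\cdot2^k}.
\end{equation}

For $m\geq1$, define $U_m=[-5,5]^3$ and $U_k=\bigcup_{z\in U_{k+1}}D(z)$ for $0\leq k<m$. Then $U:=U_0$ is contained in $[-8r^m,8r^m]^3$. Let $\Gamma=\{i\in U:i_1\geq r^m\}$. Given $B\subseteq U\setminus\Gamma$, we call $g:U\setminus B\to\R$ \emph{admissible} if it vanishes on $\Gamma$, and we write
$$\cE(g)=\sum_{\{i,j\}}(g(i)-g(j))^2,$$
where the sum runs over the edges with both ends in $U\setminus B$.

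\begin{theorem}[The dichotomy]\label{dichotomy}
There is an absolute constant $C_0$ such that, for every $m$ and every $B\subseteq U\setminus\Gamma$, one of the following holds.
\begin{itemize}
\item[(i)] We have $0\notin B$, and $g(0)^2\leq C_0\,\cE(g)$ for all admissible $g$.
\item[(ii)] There are $k\geq0$, a set $A\in\cA_k$ with $A\subseteq B$, and neighbors $y(z)\in U\setminus B$ of the points $z\in A$, such that
$$\sum_{z\in A}g(y(z))^2\leq C_0\,\cE(g)\qquad\text{for all admissible }g.$$
\end{itemize}
\end{theorem}

\begin{proof}
All constants in this proof are absolute, and no choice will depend on $g$.

\smallskip

\emph{Step 1: Coarse graining.} Put $B_0=B$. Let $B_{k+1}$ be the set of $z\in U_{k+1}$ for which $B_k\cap D(z)$ contains two points at distance greater than $8$. Points of $B_k$ are \emph{bad} at level $k$, and the other points of $U_k$ are \emph{good}.

Let $z$ be good at level $k+1$. From each of the three intervals whose product is $D(z)$, remove the corresponding coordinates of the points of $B_k\cap D(z)$. At most $9$ values are removed from each. Let $Y(z)$ be the product of the remaining sets. Any two points of $Y(z)$ are joined by the \emph{coordinate path}, which adjusts the three coordinates one after the other. This path stays in $D(z)\setminus B_k$ and has length at most $12r$.

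Put $g_0=g$, and let $g_{k+1}(z)$ be the mean of $g_k$ over $Y(z)$. For $R\subseteq U_k$, let $\cE_k(R)$ be the sum of the squared differences of $g_k$ over the edges within $R\setminus B_k$, and put $\cE_k=\cE_k(U_k)$.

Let $z,z'$ be good neighbors at level $k+1$. Both $Y(z)$ and $Y(z)\cap Y(z')$ are products of three sets with at least $r$ elements. Choose $u$ uniformly in the former and, independently, $v$ uniformly in the latter. The coordinate path from $u$ to $v$ uses a given edge with probability at most $r^{-2}$. Hence, the mean of $(g_k(u)-g_k(v))^2$ is at most $12r^{-1}\cE_k(D(z))$. The same holds with $z$ and $z'$ exchanged, so
$$(g_{k+1}(z)-g_{k+1}(z'))^2\leq\frac{24}{r}\big(\cE_k(D(z))+\cE_k(D(z'))\big).$$
Each $z$ has six neighbors, and each point lies in at most $125$ boxes $D(z)$. Thus, $\cE_{k+1}\leq18000\,r^{-1}\cE_k$, and
\begin{equation}\label{decay}
\cE_k\leq4^{-k}\cE(g).
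\end{equation}

We also record a crude estimate. Let $y'$ be good at level $k+1$, and let $R$ be a box with $D(y')\subseteq R\subseteq U_k$ and $|R|\leq(6r)^3$. The set $Y(y')$ lies in one component of $R\setminus B_k$. For $y$ in this component, the Cauchy--Schwarz inequality along simple paths gives
\begin{equation}\label{crude}
(g_k(y)-g_{k+1}(y'))^2\leq(6r)^3\cE_k(R).
\end{equation}

\smallskip

\emph{Step 2: Descent to the origin.} A \emph{contact} at level $k$ is a pair $(z,y)$ of neighbors in $U_k$ with $z$ bad and $y$ good. We claim that either (i) holds, or there is a contact $(z,y)$ at some level $k$ with $z\in D(0)$ and
\begin{equation}\label{top}
|g_k(y)|\leq C2^{-k}\cE(g)^{1/2}\qquad\text{for all admissible }g.
\end{equation}

The status of $(5,0,0)$ at level $m$, and the value of $g_m$ there, depend only on points of $\Gamma$. So this point is good and $g_m$ vanishes there. Walk from it to the origin along the axis. If we meet a bad point, we stop at the first one and have a contact. Otherwise, the origin is good at level $m$.

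Whenever the origin has been reached at level $k+1$, we walk at level $k$ within $D(0)$ from a point of $Y(0)$ to the origin. Again we stop at the first bad point, if there is one. By \eqref{decay} and \eqref{crude}, every good point $y$ visited at level $k$ satisfies $|g_k(y)|\leq C\sum_{j\geq k}2^{-j}\cE(g)^{1/2}$. If the procedure stops at a contact, we obtain \eqref{top}. If it reaches the origin at level $0$ without meeting a bad point, we obtain (i).

\smallskip

\emph{Step 3: A contact has two children.} Let $(z',y')$ be a contact at level $j+1$. Consider the box $R=D(z')\cup D(y')$, which is contained in $rz'+[-3r,3r]^3$. Let $Z$ be the component of $R\setminus B_j$ containing $Y(y')$. Let $\partial Z$ be the set of points of $R\setminus Z$ with a neighbor in $Z$. These points are bad. We claim that two of them are at distance greater than $8$.

Otherwise, $\partial Z$ lies in a cube $W$ with $9^3$ points. The set $R\setminus W$ is connected: it is the union of the coordinate plane sections of $R$ which miss $W$, such sections exist in all three directions, and sections in different directions intersect. This set avoids $\partial Z$, and it meets $Z$ since $|Y(y')|>|W|$. Hence, it is contained in $Z$. But then $B_j\cap D(z')\subseteq W$, although $z'$ is bad.

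We therefore find two contacts $(z_1,y_1)$ and $(z_2,y_2)$ at level $j$ within $R$, with $y_1,y_2\in Z$ and with $z_1,z_2$ at distance greater than $8$. Estimate \eqref{crude} applies to both $y_1$ and $y_2$.

\smallskip

\emph{Step 4: Summation.} Start from the contact $(z,y)$ at level $k$ found in Step~2, and apply Step~3 repeatedly. This yields a binary tree of contacts. The bad points of its contacts at level $j$ form a set in $\cA_{k-j}(z)$ and are, in particular, distinct. Let $A$ be this set for $j=0$.

For $a\in A$, let $y^j(a)$ be the good point of its ancestor at level $j$. A contact at level $j+1$ has $2^{j+1}$ descendants in $A$, and each point lies in the boxes $R$ of at most $7^3$ such contacts. By \eqref{decay} and \eqref{crude},
$$\sum_{a\in A}\big(g_j(y^j(a))-g_{j+1}(y^{j+1}(a))\big)^2\leq C2^j\cE_j\leq C2^{-j}\cE(g).$$
Moreover, $\sum_{a\in A}g_k(y^k(a))^2\leq C2^{-k}\cE(g)$ by \eqref{top}. The triangle inequality in $\ell^2(A)$ now gives (ii), with $y(a)=y^0(a)$.
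\end{proof}

\section{The network of a magnet}\label{sec-loops}

In this section we express the magnetization through the routing of a random network. We then show that this network contains a thick copy of a box in $\Z^3$, apart from rare defects.

\bigskip

Fix a magnet with a $(K,S)$-grid at $o$ of dimension two or three, a finite $\Lambda\ni o$, and $\beta<\infty$. From now on, constants depend only on $K$. Put
$$M=\lceil\beta KS\rceil,\qquad\tau=\beta/M,\qquad\mu=S^2\tau.$$
Then $KS\tau\leq1$. The number $\mu$ will be the large parameter.

Divide the time circle $\R/\beta\Z$ into the \emph{slabs} $(t\tau,(t+1)\tau)$, $t\in\Z/M\Z$. In each slab, draw $n_x=2s_x$ vertical \emph{lines} over each $x\in\Lambda$. They are directed upwards if $\eps_x=1$ and downwards otherwise. A configuration $\om$ is a finite set of points of two kinds. A \emph{link} joins two lines at some time, and a \emph{mark} sits on one line at some time. Let $\nu$ be the measure with density $J(x,y)/2$ in time for links between a given line over $x$ and a given line over $y$, and with density $h_x$ for marks on a given line over $x$. If $x$ lies on the grid, then the possible points on one line over $x$ have total mass
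\begin{equation}\label{mass}
\tau\sum_{y\in X}J(x,y)s_y\leq KS\tau\leq1.
\end{equation}

Follow the lines in their direction, and switch to the other line at every link. Cut these trajectories at the marks and at the ends of the slabs. The resulting arcs are the edges of a network $\cN(\om)$ with $V=\Lambda\times\Z/M\Z$. Here, the vertex $(x,t)$ collects the ends at time $t\tau$ of the lines over $x$, and all marks are identified with $\rho$. The degree of $(x,t)$ is $n_x$. Closed trajectories inside a slab which meet no mark are not part of the network; let $c_0(\om)$ be their number.

Let $\PP$ be the probability measure on pairs of a configuration $\om$ and a routing $\pi$ of $\cN(\om)$ which has density proportional to
$$2^{c_0(\om)+c(\pi)}$$
with respect to the Poisson law of intensity $\nu$ and counting measure. Given $\om$, the routing has the law of Section~\ref{sec-routings}. The next two lemmas are proved in the appendices. We write $v_o=(o,0)$.

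\begin{lemma}[Loop representation]\label{loops}
We have $\eps_o\as{S^3_o}_{\Lambda,\beta}=s_o-\frac12\EE[\ell(v_o)]$.
\end{lemma}

\begin{lemma}[Comparison with Poisson processes]\label{sandwich}
On an extension of the probability space there are $\om^-\subseteq\om\subseteq\om^+$ such that $\om^-$ and $\om^+\setminus\om^-$ are independent Poisson processes of intensities $\nu/2$ and $3\nu/2$.
\end{lemma}

We now delete all self-edges of $\cN(\om)$. \emph{From here on, $d$, $\ell$, $q$ and $\cT$ refer to this reduced network.} By Lemma~\ref{self}, its routing again has the conditional law of Section~\ref{sec-routings}, and the expectation of $q(v_o)$ is unchanged. Before the deletion we had $\ell(v_o)\leq(2s_o+2)q(v_o)$. Thus, Lemma~\ref{loops} gives
\begin{equation}\label{loss}
s_o-\eps_o\as{S^3_o}_{\Lambda,\beta}\leq(s_o+1)\,\EE[q(v_o)].
\end{equation}

Next, we define a map $\Phi:\Z^3\to X\times\Z/M\Z$ and a path for each edge of $\Z^3$.
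\begin{itemize}
\item For a three-dimensional grid, let $\Phi(i)=(\varphi(i),0)$ and use the paths $p_{ij}\times\{0\}$.
\item For a two-dimensional grid, let $\Phi(i,t)=(\varphi(i),t)$ for $i\in\Z^2$ and $t\in\Z$. Use the paths $p_{ij}\times\{t\}$, and the single steps from $\Phi(i,t)$ to $\Phi(i,t+1)$.
\end{itemize}
A \emph{bond} is a pair of consecutive points of such a path. The \emph{cell} of $i\in\Z^3$ consists of the points and bonds of the six paths belonging to the edges at $i$. Points $(x,t)$ with $x\notin\Lambda$ are read as the root $\rho$.

By (G1), we can choose $m$, independently of $\beta$, so that the cells of all $i$ with $i_1\geq r^m$ contain no vertex of $V$. Let $U$ and $\Gamma$ be as in Theorem~\ref{dichotomy}. For a two-dimensional grid we assume that $\beta$ is so large that
\begin{equation}\label{long}
M>16r^m.
\end{equation}
Then distinct times occurring in $U$ are distinct modulo $M$. In both cases, with $\kappa=6K$, each cell has at most $\kappa$ points and $\kappa$ bonds, and each $v\in V$ lies in the cells of at most $\kappa$ elements of $U$.

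To each bond with at least one end in $V$ we attach a number $N$.
\begin{itemize}
\item For $\{(x,t),(y,t)\}$ with $x,y\in\Lambda$, it counts the links of $\om^-$ in slab $t$ between a line over $x$ and a line over $y$, neither of which carries another point of $\om^+$.
\item For $\{(x,t),(y,t)\}$ with $x\in\Lambda$ and $y\notin\Lambda$, it counts the marks of $\om^-$ in slab $t$ on a line over $x$ which carries no other point of $\om^+$.
\item For $\{(x,t),(x,t+1)\}$, it counts the lines over $x$ in slab $t$ which carry no point of $\om^+$.
\end{itemize}
Put $w=e^{-4}\mu/2$. We call $i\in U$ \emph{defective} if $N<w$ for a bond of its cell, or if its cell contains a vertex $(x,t)\in V$ such that the lines over $x$ in slab $t$ carry more than $8K^2\mu$ points of $\om^+$.

\begin{proposition}[Defects are rare]\label{defects}
\begin{itemize}
\item[(a)] Let $i\in U$ be non-defective. Then the ends of each bond of its cell are both $\rho$ or are joined by at least $w$ edges. Each $v\in V$ in its cell satisfies $d(v)\leq8K^2\mu$.
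\item[(b)] There is $C_1$ such that, for $\mu\geq C_1$ and non-empty $A\subseteq U$,
$$\PP(\text{all }i\in A\text{ are defective})\leq(C_1/\mu)^{\max\{1,|A|/(2\kappa)\}}.$$
\end{itemize}
\end{proposition}

\begin{proof}
(a) Each object counted by $N$ yields its own edge between the ends of the bond, in one direction or the other. In the first case this uses (G2): the two lines have opposite directions, so their parts below the link form one arc.

If $M\geq2$, then $KS\tau\geq1/2$, and so $d(x,t)\leq n_x\leq2KS\leq4K^2\mu$. If $M=1$, then a line without points is a self-edge and has been deleted. Thus, $d(x,0)$ is at most the number of points on the lines over $x$.

\smallskip

(b) On the grid, $n_x\geq2S$. In the second of the three cases, $h_x\geq J(x,y)s_y\geq S$. By \eqref{mass}, the expectation of $N$ is, in the three cases, at least
$$n_xn_y\frac{\tau}{4}e^{-4},\qquad n_x\frac{S\tau}{2}e^{-2},\qquad n_xe^{-2}.$$
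Since $\mu\leq S$, each of these is at least $2w$.

A square integrable function $F$ of a Poisson process $\eta$ of intensity $\sigma$ satisfies the Poincar\'e inequality \cite[Theorem~18.7]{LP}
$$\operatorname{Var}F\leq\EE\int(F(\eta\cup\{p\})-F(\eta))^2\,\sigma(dp).$$
We apply it to $\om^+$, with each point labeled according to whether it belongs to $\om^-$. By \eqref{mass}, the expected number of points of $\om^+$ on the lines over one grid site in one slab is at most $4K^2\mu$. Only two sites and one slab matter for $N$, and adding a point changes $N$ by at most $2$. Hence, $\operatorname{Var}N\leq32K^2\mu$. Chebyshev's inequality, applied to the numbers $N$ and to the Poisson counts, shows that each $i$ is defective with probability at most $C_1/\mu$.

Now split the labeled process into independent parts: the links between a given pair of sites in a given slab, and the marks over a given site in a given slab. Each part influences the defectiveness of at most $2\kappa$ elements of $U$. Finner's inequality \cite{Fin} states that $\EE\prod_iF_i\leq\prod_i(\EE F_i^k)^{1/k}$ for non-negative functions of independent variables, provided that each variable enters at most $k$ of the functions. Applied to indicators, it gives the exponent $|A|/(2\kappa)$. The exponent $1$ follows by considering one element of $A$.
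\end{proof}

\section{Proof of the main estimate}\label{sec-proof}

In this section we combine the energy criterion with the dichotomy. We keep the setting of the previous section, including \eqref{long} for two-dimensional grids.

\bigskip

\begin{proposition}\label{final}
There is $C$, depending only on $K$, with $\EE[q(v_o)]\leq C/\mu$.
\end{proposition}

\begin{proof}
As $q\leq1$, we may assume that $\mu$ exceeds any given constant. Call $v\in V$ \emph{depleted} if $\ell(v)\geq w/4$. Let $B$ be the set of $i\in U$ which are defective or whose cell contains a depleted vertex. By the choice of $m$, it is disjoint from $\Gamma$.

\smallskip

\emph{Step 1: Comparison of energies.} Let $Q$ be the energy of the set of rooted edges. Call a bond \emph{conducting} if its ends are both $\rho$ or are joined by at least $w/2$ rooted edges. All edges at $\rho$ are rooted, and at most $2\ell(v)$ edges at $v\in V$ are not. By Proposition~\ref{defects}(a), a bond in the cell of a non-defective element is therefore conducting as soon as \emph{one} of its ends is $\rho$ or is not depleted.

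A pair of vertices, not both $\rho$, occurs at most $\kappa^2$ times as a bond in the cells of $U$. Thus, for all $f:V\to\R$,
\begin{equation}\label{bonds}
\sum_{i\in U}\ \sum_{\substack{\{u,v\}\text{ conducting}\\ \text{in the cell of }i}}(f(u)-f(v))^2\leq\frac C\mu Q(f).
\end{equation}
The function $g=f\circ\Phi$ is admissible. All bonds in the cell of an element of $U\setminus B$ are conducting. Hence, the Cauchy--Schwarz inequality along the paths gives
\begin{equation}\label{compare}
\cE(g)\leq\frac C\mu Q(f).
\end{equation}

\smallskip

\emph{Step 2: The first alternative.} If (i) of Theorem~\ref{dichotomy} holds for $B$, then \eqref{compare} shows that $\cT(\{v_o\},c\mu)$ holds for a constant $c>0$. By Theorem~\ref{criterion}, applied conditionally on $\om$, this case contributes at most $4/(c\mu)$ to $\EE[q(v_o)]$. It remains to show that (ii) has probability at most $C/\mu$.

\smallskip

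\emph{Step 3: The second alternative.} Let $A$ and $y(\cdot)$ be as in (ii). Suppose that at least half of the elements of $A$ are non-defective, and let $z$ be one of them. Its cell contains a depleted vertex. The path from $\Phi(y(z))$ to $\Phi(z)$ belongs to the cells of both $z$ and $y(z)$, and so it contains none. Follow this path, and continue along one of the paths at $z$ up to the first depleted vertex $v(z)$. We have crossed at most $\kappa$ bonds of the cell of $z$, and all of them are conducting by Step~1. From (ii), \eqref{bonds} and \eqref{compare} we obtain
$$\sum_zf(v(z))^2\leq2\sum_zg(y(z))^2+2\sum_z\big(f(v(z))-g(y(z))\big)^2\leq\frac C\mu Q(f)$$
for all $f$, where the sums run over the non-defective $z\in A$.

Let $A'$ be the set of the vertices $v(z)$. It has at least $\max\{1,|A|/(2\kappa)\}$ elements. By Proposition~\ref{defects}(a), each $v\in A'$ satisfies $q(v)\geq(w/4+2)/(8K^2\mu+2)$. Hence, for a constant $c>0$,
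\begin{equation}\label{witness}
\cT(A',c\mu)\text{ holds},\qquad\text{and}\qquad q(v)\geq c\ \text{ for all }v\in A'.
\end{equation}
For a fixed set $A'\subseteq V$, Theorem~\ref{criterion} bounds the probability of \eqref{witness} by $(4/(c^2\mu))^{|A'|}$.

\smallskip

\emph{Step 4: The union bound.} Put $\delta=\max\{C_1,4/c^2\}/\mu$, which we may assume to be less than $1$. Fix $A\in\cA_k$ with $A\subseteq U$. If (ii) holds with this $A$, then either at least half of $A$ is defective, or \eqref{witness} holds for a set $A'$ of the size stated above within the cells of $A$. There are at most $2^{|A|}$ choices for the defective subset, and at most $2^{\kappa|A|}$ choices for $A'$. By Proposition~\ref{defects}(b), Step~3 and \eqref{count},
$$\PP(\text{(ii) holds})\leq\sum_{k\geq0}C_2^{\,2^k}\,\delta^{\max\{1,\,2^k/(4\kappa)\}}$$
for a constant $C_2$. The terms with $2^k<8\kappa$ contribute at most $C\delta$. Each other term is at most $\delta\,(C_2\delta^{1/(8\kappa)})^{2^k}$. For large $\mu$ we have $C_2\delta^{1/(8\kappa)}\leq1/2$, and the whole sum is at most $C\delta$.
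\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have $s_o+1\leq3s_o\leq3KS$ and $1/\tau\leq KS+1/\beta$. By \eqref{loss} and Proposition~\ref{final},
$$s_o-\eps_o\as{S^3_o}_{\Lambda,\beta}\leq\frac{C}{S\tau}\leq CK+\frac{C}{\beta S}.$$
For a three-dimensional grid this holds for all $\beta<\infty$, and hence for $\beta=\infty$. This proves (b). For a two-dimensional grid it holds for all $\beta$ satisfying \eqref{long}. Letting $\beta\to\infty$ with $\Lambda$ fixed proves (a).
\end{proof}

\appendix

\section{The loop representation}

In this appendix we prove Lemma~\ref{loops}. The argument is that of \cite{Tot,AN,Nac}, see also \cite{Uel}, with the symmetrization repeated after each slab.

\begin{proof}[Proof of Lemma~\ref{loops}]
Realize $\C^{2s_x+1}$ as the symmetric subspace of $(\C^2)^{\otimes n_x}$, and $\bS_x$ as the sum of the $n_x$ operators of spin $\frac12$. The projection $\Pi$ onto the product of these subspaces is the average over all permutations of the factors at each site. It commutes with all $\bS_x$.

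At the sites with $\eps_x=-1$, conjugate every factor with the half turn about the second axis. This commutes with $\Pi$ and changes the signs of the first and third spin components. For spin $\frac12$ operators $\mathbf s$ over $x$ and $\mathbf s'$ over $y$, the operator $\eps_x\eps_y\,\mathbf s\cdot\mathbf s'$ becomes $\frac12T-\frac14$. In the basis labeled by $\uparrow,\downarrow$, the operator $T$ is given by
$$\as{a,b|T|a',b'}=\begin{cases}\delta_{ab'}\delta_{ba'}&\text{if }\eps_x=\eps_y,\\ \delta_{ab}\delta_{a'b'}&\text{if }\eps_x\neq\eps_y.\end{cases}$$
The operator $\eps_xs^3$ becomes $P-\frac12$, where $P$ projects onto $\uparrow$. Up to an additive constant, $-H_\Lambda$ thus becomes
$$\mathcal G=\sum\frac{J(x,y)}2(T-1)+\sum h_x(P-1),$$
with sums over pairs of factors and over factors. The operator $e^{\tau\mathcal G}$ is the expectation, under the Poisson law of intensity $\nu$ in one slab, of the time ordered product with a factor $T$ for each link and a factor $P$ for each mark.

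The partition function is proportional to $\tr(\Pi e^{\tau\mathcal G})^M$. Expand each $\Pi$ into permutations. Given $\om$, a choice of these permutations is the same as a routing $\pi$ of $\cN(\om)$. For fixed $(\om,\pi)$, the trace counts the assignments of $\uparrow$ and $\downarrow$ which are constant along trajectories and equal to $\uparrow$ at the marks. There are $2^{c_0(\om)+c(\pi)}$ of them.

Inserting the transform of $\eps_oS^3_o$ at time $0$ weights an assignment by the sum of its values $\pm\frac12$ over the $n_o$ passages through $v_o$. A passage of a path contributes $\frac12$, and a passage of a cycle contributes $0$ on average. The expectation is therefore $\frac12\EE[n_o-\ell(v_o)]$.
\end{proof}

\section{Comparison with Poisson processes}

In this appendix we prove Lemma~\ref{sandwich} by the standard coupling of birth and death processes, compare \cite{KM}.

\begin{proof}[Proof of Lemma~\ref{sandwich}]
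The law of $\om$ has density proportional to $W(\om)=\sum_\pi2^{c_0(\om)+c(\pi)}$ with respect to the Poisson law. Regard $\pi$ as a family of permutations joining the lines of consecutive slabs. Then the exponent is the number of closed trajectories without marks. Adding a link merges two trajectories or splits one, and adding a mark affects one trajectory. In either case the exponent changes by at most one. Hence,
$$\frac12\leq\frac{W(\om\cup\{p\})}{W(\om)}\leq2.$$

Let points $p$ be proposed in an auxiliary time at rate $2\nu$. Each has an independent uniform label $u\in[0,2]$ and an independent exponential lifetime of mean one. Starting from empty configurations, let $\om^+$ accept all proposals, let $\om^-$ accept those with $u\leq1/2$, and let $\om$ accept those with $u\leq W(\om\cup\{p\})/W(\om)$. At the end of its lifetime a point is removed from all three. Then $\om^-\subseteq\om\subseteq\om^+$ at all times.

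Since $\nu$ is finite, the triple returns to the empty state after a time of finite mean, and so it converges in law. In the limit, $\om^-$ and $\om^+\setminus\om^-$ are independent Poisson processes of the stated intensities. The middle component is a Markov process which is reversible for the law with density proportional to $W$, so this is its limit law. Finally, choose $\pi$ according to its conditional law given $\om$.
\end{proof}

\end{document}
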